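# Real general linear groups, Yangians of types B, C, D, and the Nakai–Nakanishi conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct exact functors from Harish-Chandra modules of $GL_l(\mathbb H)$, of $GL_N(\mathbb R)$, and of the double cover of $GL_N(\mathbb R)$ to finite-dimensional modules over the Yangians of types C, D and B. They send simple modules to simple modules or zero, and every simple module arises. In types C and D they turn parabolic induction into tensor product, and they express all simple $q$-characters through Kazhdan–Lusztig–Vogan polynomials. We deduce the Nakai–Nakanishi conjecture on Jacobi–Trudi determinants in types C and D, and we decompose these determinants into simple characters.

## 1. Introduction

Let $\mathfrak g=\mathfrak{so}_m$ or $\mathfrak{sp}_m$ be of type $B_n$, $C_n$ ($n\ge2$) or $D_n$ ($n\ge4$). The *depth* of a skew diagram is the length of its longest column. To a diagram $\lambda/\mu$ of depth at most $n$ and a spectral parameter $p$, Nakai and Nakanishi [NN1] attach a Jacobi–Trudi determinant $\chi_{\lambda/\mu,p}$ and a simple $U_q(\hat{\mathfrak g})$-module $V(\lambda/\mu,p)$. Their Conjecture 2.2 says, in types C and D, that the determinant is the $q$-character of a module having $V(\lambda/\mu,p)$ as a subquotient. It also says that this module is simple when $\mu=\emptyset$, assuming depth at most $n-1$ in type D.

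They note that the type A analogue follows from the Drinfeld and Arakawa–Suzuki functors [AS, A]. Those functors give much more: they express every simple character of the Yangian of $\mathfrak{sl}_n$ through Kazhdan–Lusztig polynomials. We construct the corresponding functors for the other classical types.

### Previous results

- Simple $q$-characters can be computed by the recursive $(q,t)$-character algorithm. This is due to Nakajima [N1] in types ADE, to Fujita–Hernandez–Oh–Oya [FHOO] in type B, and to Fujita–Qin [FQ] in type C. On the geometric side, Kinser and Rajchgot [KR] relate type D quiver loci to symmetric varieties.
- The Nakai–Nakanishi conjecture in type B follows from work of Hernandez [H2] and Mukhin–Young [MY].
- In types C and D, the Kirillov–Reshetikhin case follows from the $T$-system [KNH, H1]. For $\mu=\emptyset$, Chari–Greenstein, Naoi and Sam [CG, Na1, S] obtained the identity of *ordinary* characters, under restrictions on the depth. Certain minimal affinizations of type C have a unique dominant monomial [H2, Na2]. Tableau expansions of the determinants are given in [NN1, NN2]. To my knowledge the conjecture itself has remained open in these types.
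- Khoroshkin and Nazarov [KN] extended the type A functors to twisted Yangians, which are different algebras from those considered here.

### New results

Define $\kappa$, a real group $G_N$, and its complexified maximal compact subgroup $K$ as follows.

| type | $\kappa$ | $G_N$ | $K$ |
|---|---|---|---|
| $C_n$ | $n+1$ | $GL_{N/2}(\mathbb H)$, $N$ even | $Sp_N$ |
| $D_n$ | $n-1$ | $GL_N(\mathbb R)$ | $O_N$ |
| $B_n$ | $n-\frac12$ | double cover of $GL_N(\mathbb R)$ | $Pin_N$ |

Let $\mathcal H_N$ be the category of $(\mathfrak{gl}_N,K)$-modules of finite length, and write $\times$ for normalized parabolic induction. Let $\mathcal S$ be the spin module of the orthogonal space $\mathbb C^N\otimes\mathbb C^m$, and put
$$\mathcal F(\pi)=(\pi\otimes\mathcal S)^K .$$
Let $\mathrm Y(\mathfrak g)\subset \mathrm X(\mathfrak g)$ be the Yangian and the extended Yangian.

**Theorem A.** *Formula (3.1) makes $\mathcal F$ an exact functor from $\mathcal H_N$ to finite-dimensional $\mathrm X(\mathfrak g)$-modules.*

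1. *$\mathcal F$ identifies the Serre quotient $\mathcal H_N/\ker\mathcal F$ with a full subcategory closed under subquotients.*
2. *If $\pi$ is simple, then $\mathcal F(\pi)$ is zero or simple over $\mathrm Y(\mathfrak g)$. As $N$ varies, every finite-dimensional simple $\mathrm Y(\mathfrak g)$-module arises.*
3. *In types C and D, $\mathcal F(\pi_1\times\pi_2)\cong\mathcal F(\pi_1)\otimes\mathcal F(\pi_2)$.*

Now let the type be C or D. For $a,b\in\mathbb C$ with $b-a\in\mathbb Z_{>0}$, let $\delta_{a,b}$ be the relative discrete series of $G_2$ with infinitesimal character $\{a,b\}$. In type C this is a representation of $\mathbb H^\times$ of dimension $b-a$. A *parameter* $\mathfrak m$ is a multiset of such representations and, in type D, of characters $\mathrm{sgn}^\epsilon|\cdot|^\nu$ of $\mathbb R^\times$, with $\epsilon\in\{0,1\}$. It determines a standard module $I(\mathfrak m)$ with Langlands quotient $J(\mathfrak m)$.

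Call $\mathfrak m$ *admissible* if $b-a\le\kappa$ for all $\delta_{a,b}\in\mathfrak m$. In that case define a dominant monomial $Y^{\mathfrak m}$ multiplicatively by
$$\delta_{a,b}\mapsto Y_{\kappa-(b-a),\,a+b},\qquad \mathrm{sgn}^\epsilon|\cdot|^\nu\mapsto Y_{n-\epsilon,\,2\nu},\qquad Y_{0,p}=1 .$$
Every dominant monomial has this form. Write $L(Y)$ for the simple module with highest monomial $Y$.

**Theorem B.** *In types C and D, $\mathcal F(J(\mathfrak m))\cong L(Y^{\mathfrak m})$ if $\mathfrak m$ is admissible, and $\mathcal F(J(\mathfrak m))=0$ otherwise. In particular, if $\mathfrak m$ is admissible and $[J(\mathfrak m)]=\sum c_{\mathfrak m\mathfrak m'}[I(\mathfrak m')]$ is the Kazhdan–Lusztig–Vogan character formula, then*
$$\chi_q(L(Y^{\mathfrak m}))=\sum_{\mathfrak m'\ \mathrm{admissible}}c_{\mathfrak m\mathfrak m'}\prod_{\delta\in\mathfrak m'}\chi_q(L(Y^{\delta})).$$

Thus composition multiplicities in tensor products of simple modules are multiplicities in parabolically induced modules. For integer spectral parameters, the character statements hold equally for $U_q(\hat{\mathfrak g})$, with $q$ not a root of unity. Corollary 4.1 makes the formula explicit in type C.

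**Theorem C.** *Let $\mathfrak g$ be of type $C_n$ or $D_n$, and let $\lambda/\mu$ have depth at most $n$.*

1. *$\chi_{\lambda/\mu,p}$ is a sum of $q$-characters of pairwise non-isomorphic simple modules, one of which is $V(\lambda/\mu,p)$.*
2. *If $\mu=\emptyset$, and the depth is at most $n-1$ in type D, then $\chi_{\lambda,p}=\chi_q(V(\lambda,p))$.*
3. *For the connected diagram $(2,2,1^{\kappa-2})/(1)$, the determinant is not the $q$-character of a simple module.*

Parts 1 and 2 prove [NN1, Conjecture 2.2(2),(3)]. Part 3 disproves the further expectation, stated after that conjecture, that connected diagrams give simple modules. The summands in part 1 are described by cup diagrams in Theorem 6.1.

## 2. Standard facts

Put $\varphi_c(u)=\dfrac{u+c+1/2}{u+c-1/2}$. For (Y1)–(Y3), see [AMR, §§2, 3, 5].

**(Y1)** The algebra $\mathrm X(\mathfrak g)$ is generated by the coefficients of an $m\times m$ matrix $T(u)=(t_{\alpha\beta}(u))$, subject to the RTT relation for $R(u)=1-P/u+Q/(u-\kappa)$. The coproduct is matrix multiplication. The algebra is the tensor product of $\mathrm Y(\mathfrak g)$ and its centre, and the centre is generated by the coefficients of a group-like series $z(u)$.

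A finite-dimensional simple module is determined by the eigenvalues $\lambda_\alpha(u)$ of $t_{\alpha\alpha}(u)$ on its highest vector. On it, $z(u)=\lambda_1(u+\kappa)\lambda_m(u)$. Every finite-dimensional simple $\mathrm Y(\mathfrak g)$-module is a subquotient of a tensor product of fundamental modules.

**(Y2)** Let $1\le k<\kappa$. Up to a common scalar series, the highest weights of the fundamental modules with highest $\mathfrak g$-weight $\omega_k$ are exactly
$$(\underbrace{\varphi_a\varphi_b,\dots,\varphi_a\varphi_b}_{k},\ \underbrace{\varphi_b,\dots,\varphi_b}_{m-2k},\ \underbrace{1,\dots,1}_{k}),\qquad b-a=\kappa-k. \tag{2.1}$$
In type C these modules are irreducible over $\mathfrak g$.

**(Y3)** The remaining fundamental modules, in types B and D, are the spin modules with $t_{\alpha\beta}(u)=\delta_{\alpha\beta}+F_{\alpha\beta}/(u+\nu)$. Here $F_{\alpha\beta}$ are the standard generators of $\mathfrak g$.

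*Spectral parameters in types C and D.* In Drinfeld's presentation [JLM, Main Theorem], the ratio of the $\lambda_\alpha$ attached to node $k$ is evaluated at $u-(k-1)/2$ for $k<n$, and at $u-(\kappa-1)/2$ for $k=n$. The zero and the pole of the nontrivial ratio then have midpoint $(\kappa-1-p)/2$, where $p=a+b$ in (Y2) and $p=2\nu$ in (Y3). We call this module $L(Y_{k,p})$.

Other conventions replace $p$ by $\pm p+\mathrm{const}$ or exchange the spin nodes. These changes do not affect our character identities, since they are realized on $G_N$ by taking contragredients and twisting by characters.

**(Y4)** For $q$ not a root of unity, the Yangian and $U_q(\hat{\mathfrak g})$ have the same simple $q$-characters when all spectral parameters $p$ are integers [GT].

**(R1)** In types C and D, the $J(\mathfrak m)$ are the distinct simple Harish-Chandra modules. Put $|\mathfrak m|=\sum_{\delta_{a,b}\in\mathfrak m}(b-a)^2$. Then $J(\mathfrak m)$ occurs once in $I(\mathfrak m)$, and every other constituent $J(\mathfrak m')$ has $|\mathfrak m'|>|\mathfrak m|$. This is the Langlands classification [BW, IV.4]. Indeed, for a fixed infinitesimal character, the squared norm of the real Langlands exponent is a constant minus $|\mathfrak m|/2$.

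**(R2)** Let $E=(E_{ij})$ be the matrix of generators of $U=U(\mathfrak{gl}_N)$, and put
$$\Gamma(u)=(u-\tfrac N2+E)^{-1},\qquad \zeta(u)=1+\operatorname{tr}\Gamma(u).$$
On a module with infinitesimal character $\{\nu_i\}$, the series $\zeta(u)$ acts by $\prod_i\varphi_{\nu_i}(u)$. This is the Perelomov–Popov formula [M, §7.1].

## 3. The functor

### Construction

Give $W=\mathbb C^N$ and $V=\mathbb C^m$ nondegenerate forms, both skew in type C and both symmetric otherwise. Choose bases $w_i$ and $v_\alpha$, with $\langle v_\alpha,v_\beta\rangle=\delta_{\beta\alpha'}$ for $\alpha\le\beta$, where $\alpha'=m+1-\alpha$. Define dual bases by $\langle w^i,w_j\rangle=\delta_{ij}$ and $\langle v^\alpha,v_\beta\rangle=\delta_{\alpha\beta}$.

Let $Cl$ be the Clifford algebra of $W\otimes V$, with relations $xy+yx=\langle x,y\rangle$. Put
$$\psi_{i\alpha}=w_i\otimes v_\alpha,\qquad \bar\psi_{\alpha i}=w^i\otimes v^\alpha .$$

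In types C and D take $\mathcal S=\bigotimes_{\alpha=1}^n\Lambda(W\otimes v_\alpha)$, with its natural $K$-action. We call the factors *sites*.

In type B tensor this space with a simple $Cl(W)$-module, and let $w\otimes v_{n+1}$ act as $(-1)^{\deg}\otimes w$. The group $K=Pin_N$ acts diagonally, acting on $W$ by conjugation in $Cl(W)$. This differs from the covering map to $O_N$ only by a sign, so it induces the usual action on $\mathfrak{gl}_N$.

Define $K$-invariant series by
$$t_{\alpha\beta}(u)=\delta_{\alpha\beta}+\sum_{i,j}\Gamma_{ij}(u)\otimes\bar\psi_{\alpha i}\psi_{j\beta}\ \in\ (U\otimes Cl)[[u^{-1}]]. \tag{3.1}$$
They act on $\mathcal F(\pi)$. The formula is modelled on the type A homomorphism in [KN]. Here the RTT relation will be proved only on $K$-invariants.

The algebra $\mathfrak g$ acts on $\mathcal S$ by $F_{\alpha\beta}=\sum_i\bar\psi_{\alpha i}\psi_{i\beta}-\frac N2\delta_{\alpha\beta}$. Write $\dagger$ for the adjoint on $W$, so that $E_{ij}^\dagger x=\langle x,w_i\rangle w^j$. For $i\ne j$,
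$$E_{ij}-E_{ij}^\dagger\in\mathfrak k\quad\text{acts on }\mathcal S\text{ as }\sum_\gamma\psi_{i\gamma}\bar\psi_{\gamma j}. \tag{3.2}$$
Indeed, both operators are traceless, and they have the same commutators with $W\otimes V$.

### Parabolic induction

Let $W=W_1\oplus\dots\oplus W_l$ be the orthogonal decomposition belonging to a standard Levi subgroup $L$, and let $N_k=\dim W_k$. Choose the $w_i$ compatibly. Let $P$ be the block lower triangular parabolic subgroup, with nilradical $\mathfrak n$. Let $T^{(k)}(u)$ be the matrix (3.1) for $W_k$.

**Lemma 3.1.** *For a Harish-Chandra module $\sigma$ of $L$, evaluation at $1$ gives an isomorphism*
$$\mathrm{ev}:\mathcal F(\mathrm{Ind}_P\,\sigma)\to(\sigma\otimes\mathcal S)^{K\cap L}$$
*which carries $T(u)$ to $T^{(1)}(u)\cdots T^{(l)}(u)$.*

*Proof.* Frobenius reciprocity gives the isomorphism. Take $\phi\in\mathcal F(\mathrm{Ind}_P\,\sigma)$ and put
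$$y_{i\beta}=\sum_j(\Gamma_{ij}(u)\otimes\psi_{j\beta})\phi,\qquad \bar y_{i\beta}=\mathrm{ev}(y_{i\beta}).$$
The map $w_i\mapsto y_{i\beta}$ is $\mathfrak k$-equivariant, and
$$(u-\tfrac N2)y_{i\beta}+\sum_jE_{ij}y_{j\beta}=\psi_{i\beta}\phi .$$
Fix $i$ in block $k$ and apply $\mathrm{ev}$. Let $N_<$ and $N_>$ be the total sizes of the earlier and the later blocks. There are three kinds of terms.

- If $j$ is in an earlier block, then $E_{ij}\in\mathfrak n$, so $\mathrm{ev}\circ E_{ij}=0$.
- If $j$ is in block $k$, the normalization of induction gives $\mathrm{ev}\circ E_{ij}=\big(E_{ij}+\frac12(N_<-N_>)\delta_{ij}\big)\circ\mathrm{ev}$.
- If $j$ is in a later block, then $E_{ij}^\dagger\in\mathfrak n$, so we may replace $E_{ij}$ by $E_{ij}-E^\dagger_{ij}$. This element of $\mathfrak k$ sends $w_j$ to $w_i$. Equivariance and (3.2) give
$$\mathrm{ev}(E_{ij}y_{j\beta})=\bar y_{i\beta}-\sum_\gamma\psi_{i\gamma}\bar\psi_{\gamma j}\bar y_{j\beta}.$$

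The constants add up to $-\frac N2+\frac12(N_<-N_>)+N_>=-\frac{N_k}2$. Put
$$\Theta^k_{\alpha\beta}=\delta_{\alpha\beta}\,\mathrm{ev}(\phi)+\sum_{j\text{ in blocks}\,\ge k}\bar\psi_{\alpha j}\bar y_{j\beta}.$$
We have shown that
$$\sum_{j\text{ in block }k}(u-\tfrac{N_k}2+E)_{ij}\,\bar y_{j\beta}=\sum_\gamma\psi_{i\gamma}\Theta^{k+1}_{\gamma\beta}.$$
Solving for $\bar y$ gives $\Theta^k=T^{(k)}(u)\Theta^{k+1}$. Finally, $\Theta^1_{\alpha\beta}=\mathrm{ev}(t_{\alpha\beta}(u)\phi)$. ∎

In types C and D, the spin module and $K\cap L$ factor over the blocks, and the entries of each $T^{(k)}$ are even. Thus Theorem A(3) will follow once the RTT relation is proved.

### The smallest groups

**Lemma 3.2.** *Let $N=1$ in types B and D, or $N=2$ in type C, and let $\pi$ be simple. On $\mathcal F(\pi)$, the matrix $T(u)$ satisfies the RTT relation and $z(u)=\zeta(u+\kappa)$. Moreover:*

- *In type D, $\mathcal F(\mathrm{sgn}^\epsilon|\cdot|^\nu)=L(Y_{n-\epsilon,2\nu})$.*
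- *In type C, put $k=\kappa-(b-a)$. Then $\mathcal F(\delta_{a,b})$ is $L(Y_{k,a+b})$ for $k\ge0$ and is zero for $k<0$.*

*Proof.* For $N=1$ and $E=\nu$, formula (3.1) reads
$$t_{\alpha\beta}(u)=\frac{u+\nu}{u+\nu-1/2}\Big(\delta_{\alpha\beta}+\frac{F_{\alpha\beta}}{u+\nu}\Big).$$
On a highest vector, $\lambda_1=\varphi_\nu$ and $\lambda_m=1$. The claims follow from (Y1) and (Y3). The two identities even hold in $Cl^{\rm even}$, which acts faithfully on the sum of the spin modules.

In type C put $d=b-a$. The Lefschetz decomposition of $\mathcal S\cong\Lambda\mathbb C^{2n}$ is
$$\mathcal S=\bigoplus_{j=0}^{n}S^{j}W\otimes V(\omega_{n-j}).$$
So $\mathcal F(\delta_{a,b})$ is the $\mathfrak g$-module $V(\omega_k)$, or zero if $k<0$. Its highest vector $\xi$ lies in $\delta_{a,b}\otimes S^{d-1}W$. Here sites $1,\dots,k$ have degree zero, the other sites have degree one, and $S^{d-1}W$ is the space of symmetric tensors in those sites.

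At a site $\alpha$ of degree zero, $t_{\alpha\alpha}\xi=\zeta\xi=\varphi_a\varphi_b\xi$ and $t_{\alpha'\alpha'}\xi=\xi$.

At a site of degree one, $\bar\psi_{\alpha i}\psi_{j\alpha}$ acts as $\delta_{ij}-E_{ji}$, and $\bar\psi_{\alpha' i}\psi_{j\alpha'}$ acts as $E_{ji}^\dagger$. These operators agree because $W$ is a symplectic plane. Hence both $t_{\alpha\alpha}$ and $t_{\alpha'\alpha'}$ act on $\delta_{a,b}\otimes W$ as
$$1+(u-1+\Omega)^{-1},\qquad \Omega=\sum E_{ij}\otimes E^\dagger_{ji}=a+b-\sum E_{ij}\otimes E_{ji}.$$
The remaining sites contribute $S^{d-2}W$. Since $\xi$ is $K$-invariant, only the $(d-1)$-dimensional summand of $\delta_{a,b}\otimes W$ is involved. There $\sum E_{ij}\otimes E_{ji}=a-\frac12$. Thus $\Omega=b+\frac12$, and the eigenvalue is $\varphi_b$.

If $k=0$, then $T(u)=\varphi_b(u)\cdot1$ and $z(u)=\varphi_b(u+\kappa)\varphi_b(u)=\zeta(u+\kappa)$.

If $k\ge1$, the eigenvalues are (2.1). By (Y2), $V(\omega_k)$ carries a solution $T'(u)$ of the RTT relation with the same eigenvalues on $\xi$. We show that $T=T'$.

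A coefficient $D$ of $T-T'$ is a $\mathfrak g$-endomorphism of $\mathbb C^m\otimes V(\omega_k)$, where the weights of the basis vectors $e_\beta\in\mathbb C^m$ increase with $\beta$. This module is generated by $\mathbb C^m\otimes\xi$. If $D\ne0$, choose $\beta$ maximal with $D(e_\beta\otimes\xi)\neq0$. This vector is singular, so it has a nonzero component in $\mathbb C^m\otimes\xi$. By weights, that component is $e_\beta\otimes D_{\beta\beta}\xi=0$, a contradiction.

Hence $T=T'$, and (Y1) gives the formula for $z$. ∎

### The Yangian maps onto the relative Hecke algebra

Let $\mathcal B=U\otimes\operatorname{End}\mathcal S$, with $\mathfrak k$ embedded diagonally. The algebra $\mathcal A=(\mathcal B/\mathcal B\mathfrak k)^K$ is a quotient of $\mathcal B^K$, and it acts on every $\mathcal F(\pi)$.

**Proposition 3.3.** *Formula (3.1) defines a surjective homomorphism $\mathrm X(\mathfrak g)\to\mathcal A$, and $z(u)\mapsto\zeta(u+\kappa)$.*

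*Proof.* Let $\mathfrak p$ be the space of self-adjoint operators on $W$. Filtering by degree in $U$ gives
$$\operatorname{gr}\mathcal A=(\mathbb C[\mathfrak p]\otimes\operatorname{End}\mathcal S)^K .$$

We first show, following Lepowsky [Le], that the principal series separate the elements of $\mathcal A$. Let $\mathfrak{gl}_N=\mathfrak n\oplus\mathfrak a\oplus\mathfrak k$ be the Iwasawa decomposition, and let $L$ be the minimal Levi subgroup. An element $0\ne\theta\in\mathcal A$ has an image $\theta_0$ in
$$\mathcal B/(\mathfrak n\mathcal B+\mathcal B\mathfrak k)=U(\mathfrak a)\otimes\operatorname{End}\mathcal S.$$
On symbols, this projection is restriction from $\mathfrak p$ to $\mathfrak a$. Restriction is injective on invariants, because $K\mathfrak a$ is dense in $\mathfrak p$. So $\theta_0(\nu+\rho)\neq0$ for some $\nu\in\mathfrak a^*$.

Let $\sigma$ be $\mathcal S^*|_{K\cap L}$, with $\mathfrak a$ acting by $\nu$. On $\mathcal F(\mathrm{Ind}\,\sigma)=(\mathcal S^*\otimes\mathcal S)^{K\cap L}$, the element $\theta$ acts as $1\otimes\theta_0(\nu+\rho)$. This does not kill the canonical element, which proves the separation.

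By Lemmas 3.1 and 3.2, the RTT relation and $z(u)=\zeta(u+\kappa)$ hold on all principal series. Therefore they hold in $\mathcal A$.

For surjectivity, let $K_W$ be the full isometry group of $W$. Then $\operatorname{gr}\mathcal A=(\mathbb C[\mathfrak p]\otimes Cl)^{K_W}$. For $mN$ even this holds because $Cl=\operatorname{End}\mathcal S$ and $K$ maps onto $K_W$. For $mN$ odd it holds because $Cl^{\rm even}=\operatorname{End}\mathcal S$, the group $K$ maps onto $SO_N$, and $O_N=\pm SO_N$.

Filtering $Cl$ in turn gives $(\mathbb C[\mathfrak p]\otimes\Lambda(W\otimes V))^{K_W}$. By the first fundamental theorem of invariant theory, this algebra is spanned by complete contractions. A complete contraction is a product of closed loops and open chains. These are the symbols of $\operatorname{tr}E^r$ and of $\sum(E^r)_{ij}\otimes\bar\psi_{\alpha i}\psi_{j\beta}$. Both kinds of elements lie in the image of $\mathrm X(\mathfrak g)$, by expanding $\zeta(u)$ and $T(u)$. ∎

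### Proof of Theorem A

We have $\mathcal F=\operatorname{Hom}(\mathcal P,-)$ for the projective $(\mathfrak{gl}_N,K)$-module $\mathcal P=U\otimes_{U(\mathfrak k)}\mathcal S^*$, and $\operatorname{End}(\mathcal P)^{\rm op}=\mathcal A$.

If $Z$ is a finite-dimensional $\mathcal A$-module, then $\mathcal P\otimes_{\mathcal A}Z$ is finitely generated. It is also killed by an ideal of finite codimension in the centre of $U$, so it has finite length. Thus $\mathcal P\otimes_{\mathcal A}-$ is a left adjoint and right inverse of the exact functor $\mathcal F$. It follows that $\mathcal H_N/\ker\mathcal F$ is equivalent to the category of finite-dimensional $\mathcal A$-modules.

Proposition 3.3 now gives part 1. With (Y1), it gives the first assertion of part 2. Part 3 follows from Lemma 3.1.

It remains to obtain every simple module. In the orthogonal types, consider $\delta_{a,b}$ with $d=b-a$. In type B this means the genuine relative discrete series, with $d\in\frac12+\mathbb Z_{\ge0}$. Its $\mathfrak{so}_2$-weights are $\pm(d+1),\pm(d+3),\dots$, and the other component of $K$ exchanges the signs. The weight $j$ subspace of $\mathcal S$ is $\Lambda^{m/2-j}V$. Hence
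$$\mathcal F(\delta_{a,b})\cong\Lambda^kV\oplus\Lambda^{k-2}V\oplus\cdots,\qquad k=\kappa-d .$$
This is zero for $k<0$ and trivial for $k=0$. For $k\ge1$ it is simple with highest $\mathfrak g$-weight $\omega_k$, hence fundamental. Its highest vector has degree zero at site 1, so $\lambda_1=\varphi_a\varphi_b$ and $\lambda_m=1$. By (Y2), its highest weight is (2.1). In particular,
$$\mathcal F(\delta_{a,b})=L(Y_{\kappa-(b-a),\,a+b})\quad\text{in type D, for } b-a\le\kappa. \tag{3.3}$$

In types C and D, every tensor product of fundamental modules therefore lies in the image of $\mathcal F$.

In type B, $Cl^{\rm even}(V)$ is the endomorphism algebra of the spin module. By Lemma 3.1, $\mathcal F$ takes a principal series to a multiple of a tensor product of spin modules. The spectral parameters are arbitrary, and the multiple is nonzero for the $\sigma$ used in Proposition 3.3. Each $\delta_{a,b}$ is a subquotient of a principal series. So every fundamental module, and hence every simple module, is a subquotient of a product of spin modules.

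In all types, every simple module is thus a composition factor of some $\mathcal F(\pi)$. By exactness, it is the image of a composition factor of $\pi$. ∎

## 4. Simple characters

From now on the type is C or D.

**Proof of Theorem B.** By Theorem A(3), Lemma 3.2 and (3.3), $\mathcal F(I(\mathfrak m))$ is zero unless $\mathfrak m$ is admissible. In the admissible case it is a product of fundamental modules, and it contains $L(Y^{\mathfrak m})$.

For a fixed infinitesimal character, the map $\mathfrak m\mapsto Y^{\mathfrak m}$ is injective. Indeed, $Y^{\mathfrak m}$ determines all members of $\mathfrak m$ except those of the form $\delta_{a,a+\kappa}$. The remaining part of the infinitesimal character determines these, since $1+t^\kappa$ is not a zero divisor in the group ring $\mathbb Z[t^{\mathbb C}]$.

Now use descending induction on $|\mathfrak m|$, with the infinitesimal character fixed. By (R1), induction and injectivity, no constituent $J(\mathfrak m')\ne J(\mathfrak m)$ of $I(\mathfrak m)$ maps to $L(Y^{\mathfrak m})$. So $J(\mathfrak m)$ does. ∎

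Let $\mathcal R$ be the Grothendieck ring, under $\times$, of the modules whose infinitesimal characters have integer entries. By (R1), it is the polynomial ring on the classes
$$x_{ab}=[\delta_{a,b}]\quad(a<b)$$
and, in type D, the classes $s_a^+=[t\mapsto t^a]$ and $s_a^-=[t\mapsto\mathrm{sgn}(t)\,t^a]$.

We identify $\mathfrak m$ with the monomial $[I(\mathfrak m)]$, and write $[v:J]$ for the coefficient of a simple class $J$ in $v$. Then (R1) gives:

**(T)** If $v$ contains no monomial $\mathfrak m'$ with $|\mathfrak m'|<|\mathfrak m|$, then $[v:J(\mathfrak m)]$ is the coefficient of $\mathfrak m$ in $v$.

By Theorems A and B and (Y4), there is a ring homomorphism $\Phi$ from $\mathcal R$ to the ring of $q$-characters of $U_q(\hat{\mathfrak g})$. It sends $J(\mathfrak m)$ to $\chi_q(L(Y^{\mathfrak m}))$ if $\mathfrak m$ is admissible, and to $0$ otherwise.

Define a matrix $M=(M_{ab})_{a,b\in\mathbb Z}$ over $\mathcal R$ by $M_{ab}=x_{ab}$ for $a<b$, together with
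$$M_{ab}+M_{ba}=\begin{cases}0&\text{in type C},\\ s_a^+s_b^-+s_a^-s_b^+&\text{in type D}.\end{cases} \tag{4.1}$$

In type C, Theorem B has a simple explicit form. The $Sp_{2l}$-orbits $O_w$ on complete flags in $\mathbb C^{2l}$ are indexed by fixed-point-free involutions $w$. A flag in $O_w$ has an adapted basis $(u_i)$ with $\langle u_i,u_j\rangle\ne0$ exactly when $j=w(i)$. Let $P_{y,w}$ be the local intersection cohomology polynomial of $\overline{O_w}$ along $O_y$. For integers $c_1\le\dots\le c_{2l}$, put $\mathfrak m_y=\prod_{i<y(i)}M_{c_ic_{y(i)}}$.

**Corollary 4.1.** *In type C, let $\mathfrak m_w$ be nonzero and admissible, with $\dim O_w$ minimal among the involutions giving this monomial. Then*
$$\chi_q(L(Y^{\mathfrak m_w}))=\sum_y(-1)^{\dim O_w-\dim O_y}P_{y,w}(1)\prod_{i<y(i)}\Phi(M_{c_ic_{y(i)}}).$$

*Proof.* It suffices to show that $J(\mathfrak m_w)=\sum_y(-1)^{\dim O_w-\dim O_y}P_{y,w}(1)\,\mathfrak m_y$. For distinct $c_i$, this is Vogan's theorem [V2] for $GL_l(\mathbb H)$.

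In general, translate from a regular infinitesimal character to $(c_i)$ [V1, Ch. 7]. The standard class of $O_y$ goes to $\mathfrak m_y$, and a simple module goes to a simple module or zero. By the choice of $w$, the sum contains $\mathfrak m_w$ with coefficient 1. So it is a simple constituent of $I(\mathfrak m_w)$ whose class involves $\mathfrak m_w$. By (R1), it is $J(\mathfrak m_w)$. ∎

For the open orbit, the formula is the Pfaffian of $(\Phi(M_{c_ic_j}))$. When the $c_i$ are consecutive, this recovers the Pfaffian formula of [KNH].

## 5. The Jacobi–Trudi determinant is a minor of $M$

We recall the definitions of [NN1]. Let $n_0=n$ in type C and $n_0=n-1$ in type D. Put $y_{i,p}=Y_{i,p}$, except that $y_{n-1,p}=Y_{n-1,p}Y_{n,p}$ in type D. For $1\le i\le n_0$, set
$$z_{i,p}=\frac{y_{i,p+i-1}}{y_{i-1,p+i}},\qquad z_{\bar i,p}=\frac{y_{i-1,p+2\kappa-i}}{y_{i,p+2\kappa-i+1}}.$$
In type D, also set $z_{n,p}=Y_{n,p+n-2}/Y_{n-1,p+n}$ and $z_{\bar n,p}=Y_{n-1,p+n-2}/Y_{n,p+n}$.

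Let $\tau$ be the shift operator, with $\tau z_{i,p}=z_{i,p-2}\tau$. Suppressing $p$, define
$$\mathcal E^{(n_0)}=\begin{cases}1-z_n\tau z_{\bar n}\tau&\text{(C)},\\(1+z_n\tau)(1-z_{\bar n}\tau z_n\tau)^{-1}(1+z_{\bar n}\tau)&\text{(D)},\end{cases}$$
$$\mathcal E^{(i-1)}=(1+z_i\tau)\,\mathcal E^{(i)}\,(1+z_{\bar i}\tau),\qquad \mathcal E^{(0)}=\sum_k e_{k,p}\tau^k .$$
The Jacobi–Trudi determinant is
$$\chi_{\lambda/\mu,p}=\det\big(e_{\lambda_i'-\mu_j'-i+j,\ p-2(\mu'_j-j+1)}\big)_{1\le i,j\le l},\qquad l=\lambda_1 .$$
For $1\le k<\kappa$, the standard formulas for fundamental $q$-characters [KOSY, N2] say that $e_{k,p}=\chi_q(L(Y_{k,p-k+1}))$.

**Lemma 5.1.** *For all $a,b\in\mathbb Z$, we have $\Phi(M_{ab})=e_{\kappa+a-b,\ 2a+\kappa-1}$.*

*Proof.* For $a<b$, this follows from Theorem B. It remains to check that the right side satisfies the image of (4.1) under $\Phi$. These reflection relations are familiar from $T$-systems [KOSY, KNS], and we include a proof.

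Represent $f_p\tau^k$ by the matrix whose $(a,a-k)$ entry is $f_{2a+\kappa-1}$. Put $g_i(a)=y_{i,2a+\kappa+i}$. The matrix $Z_i$ of $1+z_i\tau$ is unitriangular and bidiagonal, with $(a,a-1)$ entry $g_i(a-1)/g_{i-1}(a)$. Set
$$M^{(i)}_{ab}=\mathcal E^{(i)}_{a,\,b-\kappa+i}\big/g_i(b).$$
Then $M^{(0)}$ is the right side of the lemma. Since $z_{\bar i,\,2b-\kappa+2i-1}=g_{i-1}(b)/g_i(b)$, the recursion becomes
$$M^{(i-1)}=Z_iM^{(i)}Z_i^{T}.$$

In type C, the only nonzero entries of $M^{(n)}$ are $M^{(n)}_{a-1,a}=-M^{(n)}_{a,a-1}=1/g_n(a)$. So $M^{(0)}$ is skew-symmetric.

In type D, let $\eta^+$ and $\eta^-$ be the two sequences $\eta_a=Y_{j,2a+2\kappa}^{-1}$ in which $j$ alternates between $n-1$ and $n$. The operator $\mathcal E^{(n-1)}$ is the sum of all alternating words in $z_n\tau$ and $z_{\bar n}\tau$. So its $(a,b)$ entry for $a>b$ is $\eta^+_a/\eta^+_b+\eta^-_a/\eta^-_b$. Since $1/g_{n-1}(b)=\eta_b^+\eta_b^-$, we obtain
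$$M^{(n-1)}_{ab}+M^{(n-1)}_{ba}=\eta_a^+\eta_b^-+\eta_a^-\eta_b^+ .$$
Hence $M^{(0)}$ satisfies the same relation with $\eta^\pm$ replaced by $Z_1\cdots Z_{n-1}\eta^\pm$.

The entries of these two vectors are the half-spin $q$-characters. To see this, note that the $a$-th entry has the weights of a half-spin representation and highest monomial $Y_{j,2a}$, with $j$ alternating. The variables $Y_{i,*}$ enter only through $Z_iZ_{i+1}$ for $i\le n-2$, and only through $Z_{n-1}\eta^\pm$ otherwise. The entries of these products lie in the kernel of the $i$-th screening operator, so [FM] applies.

The two vectors are therefore $\Phi(s^+)$ and $\Phi(s^-)$, in some order. ∎

For $A,B\subset\mathbb Z$ of size $l$, let $\Delta_{A,B}=\det(M_{ab})_{a\in A,\,b\in B}$, with rows and columns in increasing order. After a shift of spectral parameter we may take $p=\kappa+1$. Then Lemma 5.1 gives
$$\chi_{\lambda/\mu,\kappa+1}=\Phi(\Delta_{A,B}),\qquad a_i=i-\mu_i',\quad b_i=\kappa+i-\lambda_i' , \tag{5.1}$$
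where $A=\{a_1<\dots<a_l\}$ and $B=\{b_1<\dots<b_l\}$.

## 6. Decomposition of the minors

The *weight* of $\Delta_{A,B}$ is its infinitesimal character, the multiset union of $A$ and $B$. Points of multiplicity two are *crosses*, and points of multiplicity one are *free*. The pair $(A,B)$ labels each free point by a letter $\mathsf A$ or $\mathsf B$.

A *diagram* $c$ on a weight is a set of disjoint noncrossing cups joining free points, such that no unmatched free point lies inside a cup. The unmatched free points are *rays*. Their number is denoted $2r(c)$.

Put $\phi_c(A,B)=0$ unless every cup joins an $\mathsf A$ to a $\mathsf B$, in either order. If every cup does, let $w_1\dots w_{2r}$ be the letters on the rays, and put
$$\phi_c(A,B)=\begin{cases}\prod_{j=1}^r\epsilon(w_{2j-1}w_{2j})&\text{in type C},\\[2pt] 1&\text{in type D, } r=0,\\[2pt] [w_1=\mathsf B]\,[w_{2r}=\mathsf A]\prod_{j=1}^{r-1}\epsilon(w_{2j}w_{2j+1})&\text{in type D, } r>0.\end{cases}$$
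Here $\epsilon(\mathsf{AB})=1$, $\epsilon(\mathsf{BA})=-1$ and $\epsilon(\mathsf{AA})=\epsilon(\mathsf{BB})=0$. Square brackets denote indicators.

The function $\phi_c$ determines $c$. Its support determines the pairs, and its signs distinguish cups from pairs of rays.

In type C, let $\mathsf n(r)$ be $1$ if $l-r$ is even and $0$ otherwise. In type D, let $\mathsf n(0)=1$ and $\mathsf n(r)=2$ for $r>0$.

**Theorem 6.1.** *To each diagram $c$ one can attach a sum $J_c$ of $\mathsf n(r(c))$ simple classes, all these classes being distinct, so that*
$$\Delta_{A,B}=\sum_c\phi_c(A,B)\,J_c .$$
*The sum runs over the diagrams on the weight of $\Delta_{A,B}$.*

The combinatorics resembles that of parabolic category $\mathcal O$ [BS] and of Temperley–Lieb pfaffinants [LP]. As in the former setting, we remove cups by translating to walls.

*Proof.* After a shift, all indices lie in $[1,h]$ for some $h$. We work in the subring of $\mathcal R$ with these indices.

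**Step 1: translation functors.** Let $\mathsf e_i$, for $1\le i<h$, be the summand of $W^*\otimes-$ which replaces one entry $i+1$ of the infinitesimal character by $i$. By the tensor identity for induction, $\mathsf e_i$ is a derivation. The tensor product rules for $G_1$ and $G_2$ give
$$\mathsf e_is_a^\pm=\delta_{a,i+1}s_i^\pm,\qquad \mathsf e_iM_{ab}=\delta_{a,i+1}M_{ib}+\delta_{b,i+1}M_{ai}.$$
Here $M_{aa}=s_a^+s_a^-$ is the limit of discrete series in type D.

Together with their adjoints, these functors make the complexified ring a $\mathfrak{gl}_h$-module. It is $S(\Lambda^2\mathbb C^h)$ in type C and $S(\Lambda^2\mathbb C^h\oplus\mathbb C^h\oplus\mathbb C^h)$ in type D.

They form $\mathfrak{sl}_2$-categorifications by the construction of [CR, §7.4]. That construction uses only the Casimir tensor and the flip, which commute with $K$. So the simple classes form a perfect basis [CR, §5]. Write $\varepsilon_i(J)=\max\{p:\mathsf e_i^pJ\ne0\}$ and $\mathsf e_i^{(p)}=\mathsf e_i^p/p!$. We use two standard consequences.

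**(P1)** The map $J\mapsto\mathsf e_i^{(p)}J$ is an injection from the simple classes with $\varepsilon_i(J)=p$ to simple classes. Hence, if $\mathsf e_i^{p+1}v=0$, every simple class in $v$ has $\varepsilon_i\le p$. For those with $\varepsilon_i(J)=p$, we have $[v:J]=[\mathsf e_i^{(p)}v:\mathsf e_i^{(p)}J]$.

**(P2)** The simple classes split into crystal components, which the maps in (P1) preserve. Each component contains one *highest* class, meaning one killed by all $\mathsf e_i$. The component has the character of the irreducible $\mathfrak{gl}_h$-module with that highest weight [BK, §5].

Let $\mathcal L$ be the set of simple classes occurring in some $l\times l$ minor. For $J\in\mathcal L$, put $\phi_J(A,B)=[\Delta_{A,B}:J]$.

**Step 2: reduction to highest classes.** The operator $\mathsf e_i$ kills a minor unless the multiplicities at $(i,i+1)$ are as in the following table.

| multiplicities | $p$ | effect of $\mathsf e_i^{(p)}$ |
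|---|---|---|
| $(0,1)$ | 1 | the letter moves to $i$ |
| $(0,2)$ | 2 | the cross moves to $i$ |
| $(1,2)$ | 1 | the letter and the cross are exchanged |
| $(1,1)$ | 1 | $\mathsf{AB}$ and $\mathsf{BA}$ become a cross at $i$; $\mathsf{AA}$ and $\mathsf{BB}$ give $0$ |

No signs appear. In each case $\mathsf e_i^{p+1}$ kills all minors of the given weight, and every minor of the new weight is an image.

If $J\in\mathcal L$ and $\varepsilon_i(J)>0$, then (P1) shows that we are in one of these cases and that $\varepsilon_i(J)=p$. For the case $(0,2)$, use also that $\varepsilon_i\ge2$ by $\mathfrak{sl}_2$-theory. Thus $\mathsf e_i^{(p)}J\in\mathcal L$. Iterating, we find that the highest class in the component of $J$ belongs to $\mathcal L$.

Conversely, in each case every $J'\in\mathcal L$ of the new weight equals $\mathsf e_i^{(p)}J$ for some $J\in\mathcal L$. By (P1), $\phi_J=\phi_{J'}\circ\mathsf e_i^{(p)}$.

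Define corresponding moves $c\to c'$ on diagrams. In the first three cases, exchange the points $i$ and $i+1$. In the last case, require a cup joining them, and replace it by a cross at $i$. Then $\phi_c=\phi_{c'}\circ\mathsf e_i^{(p)}$.

These moves reduce any diagram with $2r$ rays to the diagram $c_r$ having crosses at $1,\dots,t$, where $t=l-r$, and rays at $t+1,\dots,t+2r$. Indeed, the first three moves sort the multiplicities. After that, an innermost cup joins neighbours and can be removed.

**Step 3: the highest classes.** A highest class in $\mathcal L$ has dominant weight, which is the weight of some $c_r$. We claim that there are exactly $\mathsf n(r)$ such classes of this weight, and that each has $\phi_J=\phi_{c_r}$.

*Type C.* The module $S(\Lambda^2\mathbb C^h)$ has a highest vector of this weight exactly when $t$ is even. It is then unique up to scalar, and equals the product $\mathrm{Pf}_t\,\mathrm{Pf}_{t+2r}$ of two leading principal Pfaffians. By (P1), it is proportional to a simple class. It contains the monomial
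$$\mathfrak m_0=x_{12}^2x_{34}^2\cdots x_{t-1,t}^2\;x_{t+1,t+2}\cdots x_{t+2r-1,t+2r},$$
and $|\mathfrak m_0|=l$ is the least possible value. By (T), the class is $J(\mathfrak m_0)$, and its multiplicity in a minor is the coefficient of $\mathfrak m_0$.

To compute this coefficient, set all variables other than the $x_{2j-1,2j}$ to zero. Then $M$ is block diagonal with skew $2\times2$ blocks, and the coefficient is $\phi_{c_r}$.

*Type D.* Write $\bar v$ for the result of setting all $x_{ab}=0$ in $v$. By (R1), $\overline{J(\mathfrak m)}$ is $\mathfrak m$ if $|\mathfrak m|=0$, and is zero otherwise.

The map $v\mapsto\bar v$ is injective on highest vectors. Such a vector is a function of $(M,s^+,s^-)$ invariant under $(M,s^\pm)\mapsto(gMg^T,gs^\pm)$, for $g$ lower unitriangular. A generic $M$ factors as $M_-M_+$, with $M_-$ lower triangular and $M_+$ upper unitriangular. Taking $g=(M_+^T)^{-1}$ makes $gMg^T$ lower triangular, that is, it makes all $x_{ab}$ zero.

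So a highest class $J(\mathfrak m)$ has $|\mathfrak m|=0$. Moreover, the signs in $\mathfrak m$ at adjacent free points $i,i+1$ are opposite. Otherwise $\mathsf e_i\mathfrak m$ would contain $(s_i^\pm)^2$. It would then be the image of no other monomial, so it could not cancel in $\mathsf e_iJ(\mathfrak m)$.

For a minor of the weight of $c_r$, triangularity gives
$$\overline{\Delta_{A,B}}=\prod_{a\le t}s_a^+s_a^-\cdot\overline{\Delta_{A\setminus B,\,B\setminus A}} .$$
Hence the only candidates are
$$\mathfrak m^\pm=\prod_{a\le t}s_a^+s_a^-\cdot s_{t+1}^\pm s_{t+2}^\mp\cdots s_{t+2r}^\mp ,$$
and these coincide when $r=0$.

Both candidates are highest. For $k\geq1$, the two characters of $GL_k(\mathbb R)$ with infinitesimal character $\{1,\dots,k\}$ are highest classes. By the argument above, their parameters are the two alternating monomials. Thus $\mathfrak m^\pm=\bar v$, where $v$ is a product of such characters for $k=t$ and $k=t+2r$, with the first factor omitted if $t=0$. So $J(\mathfrak m^\pm)$ occurs in the highest vector $v$, and it is highest by (P1).

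Renumber the free points $1,\dots,2r$. By (T), the multiplicity of $J(\mathfrak m^\pm)$ in the minor is
$$\det\big([\,a>b\text{ and }a-b\text{ is odd}\,]\big)_{a\in A\setminus B,\ b\in B\setminus A}.$$
For $r>0$ there is a zero row or column unless $w_1=\mathsf B$ and $w_{2r}=\mathsf A$. Assume these conditions. For $r=1$ the determinant is $1$. For $r\ge2$, consider $w_2w_3$.

- For $\mathsf{AA}$, row 3 is zero.
- For $\mathsf{BB}$, columns 1 and 3 are equal.
- For $\mathsf{AB}$, expansion along row 2 deletes the points $1,2$, with sign $+$.
- For $\mathsf{BA}$, expansion along row 3 deletes the points $2,3$, with sign $-$.

In the last two cases the remaining matrix is that of the word $\mathsf Bw_4\cdots w_{2r}$. By induction the determinant is $\phi_{c_r}$. This proves the claim.

**Step 4: counting.** Fix a highest class in $\mathcal L$ of the weight of $c_r$. By Steps 2 and 3, for every diagram $c$ with $2r$ rays, its component contains some $J\in\mathcal L$ with $\phi_J=\phi_c$. Different diagrams give different classes.

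The diagrams with $2r$ rays on a given weight correspond to the semistandard tableaux of shape $(2^{l-r},1^{2r})$ and that weight. The second column consists of the crosses and the right ends of the cups. By (P2), the classes just found exhaust the component. By Step 2, these components exhaust $\mathcal L$. ∎

## 7. Proof of Theorem C

Take $A$ and $B$ as in (5.1), and put $H(x)=\#\{i:a_i\le x\}-\#\{i:b_i\le x\}$.

**Positivity.** In type C, the depth bound gives $a_i<b_i$, so $H\ge0$. In type D it gives $b_{i+1}\ge a_{i+1}-1\ge a_i$, so $H\ge-1$.

Suppose $\phi_c(A,B)<0$. Then some factor is $\epsilon(\mathsf{BA})$. Every cup to the left of a ray contains one letter of each kind. Hence, at the first ray of that factor, $H=-1$ in type C and $H=-2$ in type D. Both are impossible.

So $\Delta_{A,B}$ is a sum of distinct simple classes with the same infinitesimal character. By Theorem B and the injectivity in its proof, $\chi_{\lambda/\mu,p}$ is a sum of distinct simple $q$-characters.

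**The constituent $V(\lambda/\mu,p)$.** Grade monomials by $\deg z_{i,p}=-\deg z_{\bar i,p}=n+1-i$. All simple roots have positive degree. Define a concave function $\beta$ on $\mathbb Z$ by
$$\beta(0)=0,\qquad \beta(k)-\beta(k-1)=\max(n+1-k,0).$$
Each weight in $e_{k,p}$ has coordinates in $\{0,\pm1\}$, at most $k$ of them nonzero. So its degree is at most $\beta(k)$. For $0\le k\le n$, equality holds only for $z_{1,p}z_{2,p-2}\cdots z_{k,p-2k+2}$.

The term of a permutation $\sigma$ in the determinant therefore has degree at most
$$S(\sigma)=\sum_j\beta(\kappa+a_j-b_{\sigma(j)}).$$
By concavity, removing an inversion does not decrease $S$. For an adjacent transposition, $S(\sigma)<S(1)$, because the column lengths are at most $n$ and $\beta$ is strictly concave at every integer $\le n$. Hence $S(\sigma)<S(1)$ for all $\sigma\neq1$.

So $\chi_{\lambda/\mu,p}$ has a unique monomial of maximal degree, namely the product of the highest monomials of the diagonal entries. It must be the highest monomial of a constituent. By definition, it is the highest monomial of $V(\lambda/\mu,p)$. This proves part 1.

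**Straight shapes.** Under the hypotheses of part 2, $A=\{1,\dots,l\}$ and $B\subset\mathbb Z_{\ge1}$. So the free points spell a word $\mathsf A^k\mathsf B^k$. If $\phi_c(A,B)\ne0$, the cups are nested around the middle of this word, and the rays spell $\mathsf A^r\mathsf B^r$.

In type D this forces $r=0$. In type C it forces $r\le1$, and only one of the two values has $\mathsf n(r)\neq0$. So $\Delta_{A,B}$ has at most one constituent, and part 2 follows from part 1.

**The constituents in type D.** Before proving part 3, we identify these explicitly. For a diagram $c$ without rays, let $A^c$ consist of the crosses and the left ends of the cups. Let $B^c$ consist of the crosses and the right ends. Put $\mathfrak m^c=\prod_iM_{a^c_ib^c_i}$. This is a monomial, and it determines $c$.

**Proposition 7.1.** *In type D, if $\lambda/\mu$ has depth at most $n-1$, then*
$$\chi_{\lambda/\mu,\kappa+1}=\sum_c\chi_q(L(Y^{\mathfrak m^c})).$$
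*The sum runs over the noncrossing perfect matchings $c$ of $A\setminus B$ with $B\setminus A$ for which $\mathfrak m^c$ is admissible.*

*Proof.* Here $H\ge0$, so a first ray cannot carry the letter $\mathsf B$. Thus only diagrams without rays contribute. It remains to show that $J_c=J(\mathfrak m^c)$.

Apply the inversion argument above to the convex function $d\mapsto\max(d,0)^2$. It shows that $\mathfrak m^c$ is the unique monomial of $\Delta_{A^c,B^c}$ minimizing $|\cdot|$. By (T), $J(\mathfrak m^c)$ occurs in this minor.

By Theorem 6.1, the minor is $J_c$ plus classes $J_{c'}$ with $\sum A^{c'}<\sum A^c$. By induction on $\sum A^c$, those classes are the $J(\mathfrak m^{c'})$. So $J_c=J(\mathfrak m^c)$. ∎

**The connected counterexample.** For $(2,2,1^{\kappa-2})/(1)$, we have $A=\{0,2\}$ and $B=\{1,\kappa\}$, where $\kappa\ge3$.

In type C, $\Delta_{A,B}=x_{01}x_{2\kappa}+x_{0\kappa}x_{12}$, and both terms map to $q$-characters of nonzero modules. For example, in type $C_2$ the three constituents have dimensions $14$, $11$ and $5$.

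In type D, Proposition 7.1 gives two constituents, with the admissible parameters $x_{01}x_{2\kappa}$ and $x_{02}x_{1\kappa}$. This proves part 3. ∎
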